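\documentclass{amsproc}
\usepackage{amssymb}
\def\Pp{\mathcal{P}}
\def\Qp{\mathcal{Q}}
\def\Kp{\mathcal{K}}
\def\Jp{\mathcal{J}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Smooth three-dimensional polytopes are normal]{Smooth three-dimensional polytopes are normal -- fibrations and averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Oda's normality conjecture in dimension three. More generally, the multiplication of sections of any two ample line bundles on a smooth projective toric threefold is surjective. Along the edges of a smooth polytope we inscribe segmental fibrations over the unit square and find unimodular parallelepipeds in them. We then show that a Minkowski average of such parallelepipeds always contains a lattice point.
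\end{abstract}

\maketitle

\section{Introduction}

This article is about adding lattice points of convex polytopes. Let $M=\Z^d$ and let $\Pp\subset\R^d$ be a $d$-dimensional polytope with vertices in $M$. We call $\Pp$ \emph{normal} when, for all $k\geq 1$, the set $k\Pp\cap M$ is the $k$-fold sumset of $\Pp\cap M$. Points of $k\Pp\cap M$ missing from this sumset are \emph{holes}. We call $\Pp$ \emph{smooth} when the primitive edge vectors at each vertex form a basis of $M$.

Smooth polytopes correspond to ample line bundles on smooth projective toric varieties, and normality of the polytope is projective normality of the resulting embedding \cite{CLS11}. The assertion that smooth polytopes are normal is known as Oda's conjecture. It comes from a list of problems of 1997 \cite{Od97}, and it was the subject of the workshop \cite{HHM07}.

For polygons the matter is settled, also for sums of two different polygons \cite{Fa02,HNPS08}. In dimension three normality has been established for special classes of smooth polytopes: those with at most $16$ lattice points \cite{Lu13}, the centrally symmetric ones \cite{BHH19}, and, by Ogata, those without interior lattice points and those whose variety maps onto the projective line (see \cite{Og12} and the account in \cite{Og26}). In any dimension Gubeladze \cite{Gu12} proved normality when all edges have lattice length at least $4d(d+1)$. Our aim is to answer the following questions.

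\begin{question}\label{QuestionMain}
$ $
\begin{enumerate}
\item \cite{Od97}, \cite{HHM07}, \cite[Question (N)]{Br11}, case $d=3$. Is every smooth three-dimensional polytope normal?\newline
Equivalently, does every ample line bundle on a smooth projective toric threefold give a projectively normal embedding?
\item \cite{Od97}, case of two ample divisors and $d=3$. Let $\Pp,\Qp$ be smooth three-dimensional polytopes with the same normal fan. Is it true that $(\Pp\cap M)+(\Qp\cap M)=(\Pp+\Qp)\cap M$?\newline
Equivalently, is $H^0(X,L)\otimes H^0(X,L')\rightarrow H^0(X,L\otimes L')$ surjective for all ample $L,L'$ on a smooth projective toric threefold $X$?
\end{enumerate}
\end{question}

Both answers are positive (Theorem \ref{TheoremMain}).

Our construction resembles the one by which Laso\'n and Micha\l ek \cite{LM17} produce holes. They place lattice segments over the vertices of a unimodular polytope. Each decomposition of a point in the base then accounts for one interval in the fiber, and the holes are the gaps between these intervals. Such lattice segmental fibrations were introduced in \cite{BDGM15}, and the example over a square is due to Bruns and Gubeladze \cite{BG09}. In our setting the opposite happens. A smooth polytope with at least six facets contains a segmental fibration over the unit square at each vertex. Smoothness forces the two intervals to overlap, and the overlap leaves room for a unimodular parallelepiped.

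Parallelepipeds were used to prove normality in \cite{Gu12,BHH19}, by covering the polytope or a part of it. Ours lie near the vertices and need not cover much, so we take their Minkowski averages. To find a lattice point in an average we use the standard technique of isolating a point by a multiplier ideal \cite{La04}. This technique was applied to projective normality of abelian varieties in \cite{LPP11}, and positivity at the general point of a toric variety was related to lattice points in \cite{AI20}.

Section \ref{Section2} contains the general constructions. In Section \ref{Section3} we specialize to smooth three-dimensional polytopes and compute the fibers. In Section \ref{Section4} we answer Question \ref{QuestionMain}.

\section{Constructions}\label{Section2}

\subsection{Segmental fibrations over the square}

A \emph{unimodular parallelepiped} is a Minkowski sum $p+[0,g_1]+\dots+[0,g_d]$, where $p\in M$ and $g_1,\dots,g_d$ is a basis of $M$. We need the following special case of the notion from \cite[Section 2.1]{LM17}.

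\begin{definition}
Let $I_{00},I_{10},I_{01},I_{11}\subset\R$ be segments of positive length with integer endpoints. The convex hull of the four sets $\{(i,j)\}\times I_{ij}\subset\R^3$ is the \emph{segmental fibration over the square} with fibers $I_{ij}$.
\end{definition}

Over the point $(1,1)$ the sums of two lattice points of such a polytope fill the intervals $I_{00}+I_{11}$ and $I_{10}+I_{01}$, one for each diagonal. In \cite{LM17} one fiber is shifted so far that these intervals separate. In the fibrations below their endpoints differ by at most one.

\begin{lemma}\label{LemmaFibration}
Let $\ell$ and $b_1\geq b_2$ be integers and let $\varepsilon,\varepsilon'\in\{0,1\}$. Suppose that
$$I_{00}=[0,\ell],\quad I_{10}=[0,\ell+b_1],\quad I_{01}=[0,\ell+b_2],\quad I_{11}=[\varepsilon,\ell+b_1+b_2-\varepsilon']$$
have positive lengths. Then the fibration with these fibers contains the unimodular parallelepiped
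$$[0,(1,0,\varepsilon)]+[0,(0,1,0)]+[0,(0,0,1)].$$
\end{lemma}

\begin{proof}
We have to check that $I_{00},I_{01}$ contain $[0,1]$ and that $I_{10},I_{11}$ contain $[\varepsilon,\varepsilon+1]$. This follows from positivity of the lengths, except for $I_{10}$ when $\varepsilon=1$. In that case, if $b_1\geq 1$, then $\ell+b_1\geq 2$. If $b_1\leq 0$, then $b_2\leq 0$ and $\ell+b_1\geq\ell+b_1+b_2-\varepsilon'\geq 2$.
\end{proof}

\subsection{Averages of parallelepipeds}

Let $Y$ be a smooth complex variety of dimension $d$. The multiplier ideal $\Jp(E)$ of an effective $\Q$-divisor $E$ on $Y$ is compatible with restriction to open subsets. We use four standard facts about it.
\begin{enumerate}
\item[(a)] If $E_1,\dots,E_r$ are reduced simple normal crossing divisors and $\mu_i\geq 0$ are rational with $\sum\mu_i<1$, then $\Jp(\sum\mu_iE_i)$ is trivial. Indeed, each pair $(Y,E_i)$ is log canonical. So if a prime divisor on a common log resolution has coefficient $k$ in the relative canonical divisor, then each $E_i$ has order at most $k+1$ along it, and $\sum\mu_iE_i$ has order less than $k+1$.
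\item[(b)] If $H$ is a general member of a base point free linear system and $0\leq c<1$ is rational, then $\Jp(E+cH)=\Jp(E)$ \cite[Example 9.2.29]{La04}.
\item[(c)] If $E$ has multiplicity at least $d$ at a point, then $\Jp(E)$ is nontrivial at this point \cite[Proposition 9.3.2]{La04}.
\item[(d)] (Nadel vanishing) If $Y$ is projective, $N$ is an integral divisor and $N-E$ is ample, then $H^1(Y,\mathcal{O}_Y(K_Y+N)\otimes\Jp(E))=0$ \cite[Theorem 9.4.8]{La04}.
\end{enumerate}

\begin{theorem}\label{TheoremAverage}
Let $\Pi_1,\dots,\Pi_r\subset\R^d$ be unimodular parallelepipeds and let $\lambda_1,\dots,\lambda_r\geq 0$ be rational numbers with sum $1$. Then the Minkowski sum $B=\lambda_1\Pi_1+\dots+\lambda_r\Pi_r$ contains a lattice point.
\end{theorem}

\begin{proof}
Let $T=(\C^*)^d$ be the torus with coordinates $t_1,\dots,t_d$, characters $\chi^m$ for $m\in M$, and identity $\mathbf{1}$. For $\Pi_i=p_i+\sum_k[0,g_{ik}]$ put
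$$f_i=\chi^{p_i}\prod_{k=1}^d(1-\chi^{g_{ik}}).$$
The Newton polytope of $f_i$ is $\Pi_i$. For fixed $i$ the characters $\chi^{g_{ik}}$ are coordinates on $T$. Hence $f_i$ defines a reduced simple normal crossing divisor on $T$, of multiplicity $d$ at $\mathbf{1}$. Fix a rational number $0<\eta<1/d$. Let $h$ be a general linear combination of $1-t_1,\dots,1-t_d$. Its Newton polytope is the standard simplex $\Delta$.

Choose a smooth polytope $A$, independent of $\eta$, whose normal fan refines those of $\Delta$ and of all $\Pi_i$. It exists by projective toric resolution of singularities \cite[Section 11.1]{CLS11}. Let $Y$ be its toric variety, with primitive ray generators $v_j$ and invariant prime divisors $D_j$. For a rational polytope $R$ put
$$D_R=-\sum_j\min_{x\in R}\langle v_j,x\rangle\, D_j.$$
This assignment respects Minkowski sums and positive scalings, and $D_A$ is ample. For a Laurent polynomial $f$ with Newton polytope $R$, let $Z(f)$ be the closure in $Y$ of its divisor on $T$. Then $Z(f)=\operatorname{div}(f)+D_R$. Now set
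$$R=(1-\eta)B+d\eta\Delta+\eta A,\qquad N=\lceil D_R\rceil,$$
$$E=(1-\eta)\sum_i\lambda_iZ(f_i)+d\eta\, Z(h)+(N-D_R).$$
The divisor $E$ is effective, and $N-E$ is $\Q$-linearly equivalent to the ample divisor $\eta D_A$. Let $V\subset Y$ be the subscheme defined by $\Jp(E)$.

\begin{claim}
As a set, $V\cap T=\{\mathbf{1}\}$.
\end{claim}
\begin{proof}
The divisor $N-D_R$ is supported outside $T$. On $T\setminus\{\mathbf{1}\}$ the functions $1-t_k$ have no common zero, and $d\eta<1$. So $\Jp(E)$ is trivial there by (b) and (a). The multiplicity of $E$ at $\mathbf{1}$ is $(1-\eta)d+d\eta=d$, so $\mathbf{1}\in V$ by (c).
\end{proof}

Thus $\mathbf{1}$ is an isolated point of $V$, and the restriction of $\mathcal{O}_Y(K_Y+N)$ to $V$ has a nonzero section. By (d) this section extends to $Y$. Write $D_R=\sum r_jD_j$ and take $K_Y=-\sum D_j$. Sections of an invariant divisor are spanned by characters, so there is $m\in M$ with
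$$\langle v_j,m\rangle\geq 1-\lceil r_j\rceil>-r_j\quad\text{for all }j.$$
All facet normals of $R$ are among the $v_j$, hence $m\in R$. As $\eta$ tends to $0$, the polytopes $R$ converge to $B$ in the Hausdorff metric. Since $B$ is compact and $M$ is closed, $B$ meets $M$.
\end{proof}

\subsection{A criterion at the vertices}

Let $\Pp$ be a smooth polytope with facets $F_j$ and primitive inner normals $v_j$. The \emph{height} above $F_j$ is the affine function
$$x_j=\langle v_j,\cdot\rangle-\min_{\Pp}\langle v_j,\cdot\rangle.$$
We identify a maximal cone $\sigma$ of the normal fan with the set of indices of its rays. The heights $x_j$ for $j\in\sigma$ are lattice coordinates centered at the corresponding vertex. The unit vectors of this coordinate system are the first lattice points on the edges at that vertex, so they lie in $\Pp$.

\begin{proposition}\label{PropositionCriterion}
Let $\Pp,\Qp$ be smooth polytopes with the same normal fan, and denote their vertices by $p_\sigma,q_\sigma$. Let $u\in(\Pp+\Qp)\cap M$ have heights $u_j$ in $\Pp+\Qp$. Suppose that for each maximal cone $\sigma$ there is a basis $g_1,\dots,g_d$ of $M$ such that $\Pi_\sigma=\sum_k[0,g_k]$ and $g_\sigma=\sum_kg_k$ satisfy
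$$p_\sigma+\Pi_\sigma\subset\Pp,\qquad q_\sigma+\Pi_\sigma\subset\Qp,\qquad\langle v_j,g_\sigma\rangle\leq u_j\ \text{ for all }j\in\sigma.$$
Then $u\in(\Pp\cap M)+(\Qp\cap M)$.
\end{proposition}

\begin{proof}
Put $c_\sigma=p_\sigma+q_\sigma+g_\sigma$. For $j\in\sigma$ we have $u_j=\langle v_j,u-p_\sigma-q_\sigma\rangle$. Therefore $\langle w,c_\sigma\rangle\leq\langle w,u\rangle$ for every $w$ in the cone $\sigma$. These cones cover the dual space, so no linear functional is smaller at $u$ than at all points $c_\sigma$. Hence $u$ is a convex combination $\sum\lambda_\sigma c_\sigma$, and the coefficients can be chosen rational.

Let $B=\sum\lambda_\sigma(p_\sigma+\Pi_\sigma)$. By convexity $B\subset\Pp$. As $g_\sigma-\Pi_\sigma=\Pi_\sigma$, we also have
$$u-B=\sum\lambda_\sigma(q_\sigma+\Pi_\sigma)\subset\Qp.$$
Theorem \ref{TheoremAverage} gives a lattice point $m\in B$, and $u=m+(u-m)$.
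\end{proof}

\section{Columns}\label{Section3}

In this section $\Pp$ is a smooth three-dimensional polytope with at least six facets. It is simple, so two distinct facets that meet share an edge, and three distinct facets that meet share a vertex. A simple three-dimensional polytope with $f$ facets has $2f-4$ vertices. Thus $\Pp$ has at least eight vertices.

\subsection{Triangular facets}

The triangle $\conv\{(0,0),(i,0),(0,j)\}$ with $i,j\geq1$ is smooth only when $i=j$. So every smooth triangle is a dilated unimodular triangle. Let $F_s$ be a triangular facet with sides of lattice length $m$, and let $F_1,F_2,F_3$ be its neighbors. Then
\begin{equation}\label{EqTriangle}
x_1+x_2+x_3=m+ax_s,
\end{equation}
where the integer $a$ is given by $v_1+v_2+v_3=av_s$. Put $n=m+a$. We say that the edges $F_1\cap F_2$, $F_2\cap F_3$, $F_1\cap F_3$ \emph{leave} $F_s$. In the coordinates $(x_1,x_2,x_s)$ their first lattice points outside $F_s$ are
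\begin{equation}\label{EqPoints}
w_0=(0,0,1),\qquad w_1=(n,0,1),\qquad w_2=(0,n,1).
\end{equation}
Since $x_1,x_2,x_3\geq0$ on $\Pp$, we get $\Pp\cap\{x_s=1\}=\conv\{w_0,w_1,w_2\}$.

\begin{lemma}\label{LemmaTriangle}
For a triangular facet $F_s$ as above:
\begin{enumerate}
\item $F_1\cap F_2\cap F_3=\emptyset$, and no other triangular facet meets $F_s$,
\item no facet other than $F_1,F_2,F_3,F_s$ meets all three edges leaving $F_s$,
\item $n\geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A common vertex of $F_1,F_2,F_3$, together with the vertices of $F_s$, would form a connected component of the graph of $\Pp$. Then $\Pp$ would have four vertices. If a neighbor of $F_s$, say $F_1$, were a triangle, its vertex outside $F_s$ would be such a common vertex.

(2) Such a facet meets the three edges in three pairwise adjacent vertices. Together with the vertices of $F_s$ they form a connected component of the graph, so $\Pp$ would have six vertices.

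(3) If $n\leq 1$, then $a\leq 0$. By \eqref{EqTriangle}, every lattice point of $\Pp$ outside $F_s$ has $x_1+x_2+x_3\leq 1$, so two of these heights vanish. Hence all vertices lie on the three edges leaving $F_s$, and there are at most six of them.
\end{proof}

\begin{definition}
A \emph{cap} is a triangular facet for which $a\geq 1$ in \eqref{EqTriangle}. We put $\varepsilon_j=1$ if $F_j$ is a cap, and $\varepsilon_j=0$ otherwise.
\end{definition}

Notice that $\varepsilon_j$ depends only on the normal fan.

\begin{lemma}\label{LemmaCorner}
Let $F_1\cap F_2\cap F_s$ be any vertex. Then the point with coordinates $(x_1,x_2,x_s)=(1,1,\varepsilon_s)$ belongs to $\Pp$.
\end{lemma}

\begin{proof}
If $F_s$ is a cap, then $n\geq 2$ and
\begin{equation}\label{EqConvex}
(1,1,1)=\frac{n-2}{n}\,w_0+\frac1n\,w_1+\frac1n\,w_2.
\end{equation}
If $F_s$ is a triangle but not a cap, then $m\geq n\geq 2$, so $(1,1,0)\in F_s$. Otherwise $F_s$ has a vertex $(i,j,0)$ with $i,j\geq 1$. The segment joining it to $(0,1,0)$ contains a point $(1,y,0)$ with $y\geq 1$. Since $(1,0,0)\in F_s$, we get $(1,1,0)\in F_s$.
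\end{proof}

\subsection{Definition of $\Kp_e$}

Let $e=F_1\cap F_2$ be an edge of lattice length $\ell$, with endpoints $e\cap F_s$ and $e\cap F_t$. A lattice step along $e$ raises one of $x_s,x_t$ by one and lowers the other by one. Hence
\begin{equation}\label{EqEdge}
x_s+x_t=\ell+b_1x_1+b_2x_2,
\end{equation}
where the integers $b_1,b_2$ are given by $v_s+v_t=b_1v_1+b_2v_2$. We call $e$ \emph{admissible} if neither $F_1$ nor $F_2$ is a cap. By Lemma \ref{LemmaTriangle} (1) a vertex lies on at most one cap. So every vertex is an endpoint of an admissible edge.

For an admissible edge we use the coordinates $(x_1,x_2,x_s)$ and define the \emph{column} $\Kp_e$ as the convex hull of the points
$$(0,0,0),\ (0,0,\ell),\qquad (1,0,0),\ (1,0,\ell+b_1),$$
$$(0,1,0),\ (0,1,\ell+b_2),\qquad (1,1,\varepsilon_s),\ (1,1,\ell+b_1+b_2-\varepsilon_t).$$
The first points of the four pairs are the vertex $e\cap F_s$, two unit vectors at this vertex, and the point from Lemma \ref{LemmaCorner}. By \eqref{EqEdge}, the second points are the analogous four points at the vertex $e\cap F_t$. Therefore $\Kp_e\subset\Pp$.

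\subsection{Fibers of $\Kp_e$}

\begin{theorem}\label{TheoremColumn}
For every admissible edge $e$ the four numbers
$$\ell,\qquad \ell+b_1,\qquad \ell+b_2,\qquad \ell+b_1+b_2-\varepsilon_s-\varepsilon_t$$
are positive. Thus $\Kp_e$ is a segmental fibration over the square, with fibers
$$[0,\ell],\quad[0,\ell+b_1],\quad[0,\ell+b_2],\quad[\varepsilon_s,\ell+b_1+b_2-\varepsilon_t].$$
\end{theorem}

\begin{proof}
Clearly $\ell\geq1$. The facet $F_2$ is not a cap, so Lemma \ref{LemmaCorner} with $F_2$ in the role of $F_s$ gives $(1,0,1)\in\Pp$. At this point $x_t=\ell+b_1-1$, hence $\ell+b_1\geq 1$. In the same way $\ell+b_2\geq 1$.

The fourth number is symmetric in $s$ and $t$, so we may assume $\varepsilon_s\geq\varepsilon_t$. It equals $x_t(z)-\varepsilon_t$, where $z=(1,1,\varepsilon_s)\in\Pp$. The following two claims complete the proof.

\begin{claim}
We have $x_t(z)\geq 1$.
\end{claim}
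\begin{proof}
Suppose that $z\in F_t$. Assume first that $F_s$ is a cap, with third neighbor $F_3$. By Lemma \ref{LemmaTriangle} (1) we have $F_t\neq F_3$. By \eqref{EqConvex} the points $w_1,w_2$ lie in $F_t$. So $F_t$ meets all three edges leaving $F_s$, contrary to Lemma \ref{LemmaTriangle} (2).

Now let $\varepsilon_s=0$. Then $\ell+b_1+b_2=0$, so the integers $n_1=-b_1=\ell+b_2$ and $n_2=-b_2=\ell+b_1$ are positive. Equation \eqref{EqEdge} becomes
$$n_1x_1+n_2x_2+x_s+x_t=n_1+n_2.$$
The point $z$ lies in $F_s\cap F_t$, which is therefore an edge. Take another lattice point of this edge. It satisfies $n_1x_1+n_2x_2=n_1+n_2$ and $(x_1,x_2)\neq(1,1)$. Hence one of these two heights vanishes, say $x_1$. Then $F_1\cap F_s\cap F_t$ is a vertex, and $F_1$ is a triangle with neighbors $F_2,F_s,F_t$. By \eqref{EqTriangle} the function $x_2+x_s+x_t$ is constant on $F_1$, which forces $n_2=1$. So for the triangle $F_1$ equation \eqref{EqTriangle} reads
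$$x_2+x_s+x_t=(n_1+1)-n_1x_1.$$
Its invariant $n$ equals $1$, contrary to Lemma \ref{LemmaTriangle} (3).
\end{proof}

\begin{claim}
If both $F_s$ and $F_t$ are caps, then $x_t(z)\geq 2$.
\end{claim}
\begin{proof}
Otherwise $x_t(z)=1$, that is $\ell+b_1+b_2=2$. Then one of $b_1,b_2$ is not positive, say $b_2\leq 0$. These assumptions are symmetric in $s$ and $t$. Let $F_3$ and $F_4$ be the third neighbors of $F_s$ and $F_t$, respectively. We have
$$x_1+x_2+x_3=m+ax_s,\qquad x_1+x_2+x_4=m'+a'x_t$$
with $a,a'\geq 1$. Put $n=m+a$ and $n'=m'+a'$. By Lemma \ref{LemmaTriangle} (1) and (2), the facet $F_3$ differs from $F_t$ and from $F_4$. So it is disjoint from $F_t$.

The points $w_1,w_2$ from \eqref{EqPoints} lie in $F_3$, hence $x_t(w_1),x_t(w_2)\geq 1$. Moreover, $x_t(w_0)=x_t(w_2)-nb_2\geq 1$. Since $x_t(z)=1$, equation \eqref{EqConvex} forces $x_t(w_2)=1$. It follows that $n'-n=x_4(w_2)\geq 0$. By symmetry also $n-n'\geq 0$. Thus $x_4(w_2)=0$, and $w_2$ is the vertex $F_1\cap F_3\cap F_4$.

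Make one lattice step from $w_2$ along the edge $F_1\cap F_4$, towards $F_t$. The height $x_t$ drops by $1$, so $x_2$ drops by $a'$. By \eqref{EqEdge} the height $x_s$ grows by $1-a'b_2\geq 1$. Hence $x_3$ grows by $a(1-a'b_2)+a'\geq 2$. But $\Pp$ is smooth at $w_2$, so this step must raise $x_3$ by exactly $1$, a contradiction.
\end{proof}

In each case $x_t(z)>\varepsilon_t$, as required.
\end{proof}

\section{Applications}\label{Section4}

For points on the boundary we use the known result in the plane.

\begin{proposition}[Fakhruddin \cite{Fa02}; Haase, Nill, Paffenholz, Santos \cite{HNPS08}]\label{PropositionPolygons}
If $F,G\subset\R^2$ are smooth polygons with the same normal fan, then $(F\cap\Z^2)+(G\cap\Z^2)=(F+G)\cap\Z^2$.
\end{proposition}

\begin{theorem}\label{TheoremMain}
If $\Pp,\Qp\subset\R^3$ are smooth three-dimensional polytopes with the same normal fan, then
$$(\Pp\cap M)+(\Qp\cap M)=(\Pp+\Qp)\cap M.$$
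\end{theorem}

\begin{proof}
Let $u\in(\Pp+\Qp)\cap M$ have heights $u_j\geq 0$ in $\Pp+\Qp$. The height of $p+q$ in $\Pp+\Qp$ is the sum of the heights of $p$ in $\Pp$ and of $q$ in $\Qp$.

Suppose first that there are five facets. By Kleinschmidt's classification \cite{Kl88}, \cite[Section 7.3]{CLS11}, the indices split into two sets $S,S'$ such that
$$\sum_{i\in S}v_i=0,\qquad\sum_{j\in S'}v_j=\sum_{i\in S}a_iv_i.$$
Here the $a_i$ are non-negative integers, one of which is zero, and the maximal cones arise by omitting one index from each set. So the heights identify $\Pp\cap M$ with the non-negative integer solutions of
$$\sum_{i\in S}x_i=\alpha_\Pp,\qquad\sum_{j\in S'}x_j=\beta_\Pp+\sum_{i\in S}a_ix_i,$$
where $\alpha_\Pp,\beta_\Pp\geq 0$. The same holds for $\Qp$, and for $\Pp+\Qp$ the constants add. Choose integers $0\leq x_i\leq u_i$, for $i\in S$, with sum $\alpha_\Pp$. Then $\sum_{j\in S'}u_j$ is the sum of the non-negative integers $\beta_\Pp+\sum a_ix_i$ and $\beta_\Qp+\sum a_i(u_i-x_i)$. So we can choose integers $0\leq x_j\leq u_j$, for $j\in S'$, whose sum is the first of these numbers. This decomposes $u$. If there are four facets, then the normals sum to zero and only the first step is needed.

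Now suppose that there are at least six facets. If $u_j=0$ for some $j$, we apply Proposition \ref{PropositionPolygons} to the $j$-th facets of $\Pp$ and $\Qp$. Suppose that $u_s=1$ for a cap $F_s$, and let $m_\Pp,m_\Qp$ be the side lengths of this cap in $\Pp,\Qp$. By \eqref{EqPoints}, the section of $\Pp+\Qp$ at height one above the cap is a triangle with side $m_\Pp+m_\Qp+a$. It is the sum of the lattice triangles $\Pp\cap\{x_s=1\}$ and $\Qp\cap\{x_s=0\}$, so Proposition \ref{PropositionPolygons} applies again.

We are left with the case $u_j\geq 1+\varepsilon_j$ for all $j$. Let $\sigma$ be a maximal cone. Write $\sigma=\{1,2,s\}$ so that the edge $e=F_1\cap F_2$ is admissible and $b_1\geq b_2$ in \eqref{EqEdge}. This choice refers only to the fan, so we make the same one for $\Pp$ and $\Qp$. Let $e_1,e_2,e_s$ be the basis of $M$ dual to $v_1,v_2,v_s$, and put
$$\Pi_\sigma=[0,e_1+\varepsilon_se_s]+[0,e_2]+[0,e_s].$$
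By Theorem \ref{TheoremColumn} and Lemma \ref{LemmaFibration} we have $p_\sigma+\Pi_\sigma\subset\Kp_e\subset\Pp$. Likewise $q_\sigma+\Pi_\sigma\subset\Qp$. On the sum of the three generators of $\Pi_\sigma$ the functionals $v_1,v_2,v_s$ take the values $1,1,1+\varepsilon_s$. These are at most $u_1,u_2,u_s$, respectively. Proposition \ref{PropositionCriterion} now decomposes $u$.
\end{proof}

The answers to Question \ref{QuestionMain} follow.
\begin{enumerate}
\item Yes. For $k\geq 2$ the polytopes $\Pp$ and $(k-1)\Pp$ have the same normal fan. By Theorem \ref{TheoremMain} and induction on $k$, the polytope $\Pp$ is normal.
\item Yes, this is Theorem \ref{TheoremMain}. Lattice points index monomial bases of the spaces of sections, so the geometric form holds over every field.
\end{enumerate}

\begin{corollary}
$ $
\begin{enumerate}
\item Let $X$ be a smooth projective toric threefold, embedded by the complete linear system of an ample line bundle. Then $X$ is arithmetically Cohen--Macaulay, and its ideal has Castelnuovo--Mumford regularity at most $4$.
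\item Let $\Pp_0,\dots,\Pp_r$ be smooth three-dimensional polytopes with the same normal fan, and let $\delta_0,\dots,\delta_r$ be the vertices of the standard simplex in $\R^r$. Then the $(r+3)$-dimensional Cayley polytope $\conv\bigcup_i(\Pp_i\times\{\delta_i\})$ is normal.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By normality, the homogeneous coordinate ring is the Ehrhart ring of the polytope. It is Cohen--Macaulay by Hochster's theorem \cite[Chapter 6]{BG09}. Its regularity is therefore the degree of the numerator of the Ehrhart series, which is at most $3$.

(2) A lattice point of the $k$-th dilation has the form $(y,\sum k_i\delta_i)$, where $k_i\geq 0$ are integers with sum $k$ and $y\in\sum k_i\Pp_i$. Applying Theorem \ref{TheoremMain} repeatedly, we write $y$ as a sum of $k$ lattice points, $k_i$ of them in $\Pp_i$.
\end{proof}

Theorem \ref{TheoremAverage} and Proposition \ref{PropositionCriterion} hold in all dimensions, but Section \ref{Section3} is specific to dimension three. We do not settle Oda's conjecture for $d\geq 4$. Nor do we treat the version of his problem in which the second line bundle is only nef.

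\end{document}
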